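\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{fullpage}

\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\HH{{\mathbb H}}
\newcommand\W{{\mathcal W}}
\newcommand\Id{\mathrm{Id}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[The 1-d cubic NLS at the logarithmic endpoint]{Energy bounds and
well-posedness for the 1-d cubic NLS equation at the logarithmic endpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cubic Nonlinear Schr\"odinger equation on the line, with either
sign. We prove a-priori bounds which are uniform in time, as well as global
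well-posedness, for data satisfying
$\int \langle\xi\rangle^{-1}\log(2+|\xi|)\,|\hat u_0|^2d\xi<\infty$.
This is optimal: norm inflation occurs if the logarithm is replaced by any
monotone weight of slower growth. The result goes beyond the a-priori bounds
of Koch-Tataru and Killip-Vi\c{s}an-Zhang, and beyond the well-posedness
theorem of Harrop-Griffiths-Killip-Vi\c{s}an in $H^s$, $s>-\frac12$.
The main tools are a bi-Lipschitz change of variables built from Jost
solutions, and a compactness argument for space-time transfer matrices.
\end{abstract}
\maketitle

\section{Introduction}

This article concerns the cubic Nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
iu_t+u_{xx}=2\nu|u|^2u,\qquad u(0)=u_0,
\end{equation}
on the real line, where $\nu=1$ in the defocusing case and $\nu=-1$ in the
focusing case. The normalization of \cite{KT12} is recovered by passing to
$\sqrt2\,\bar u$. The scaling symmetry
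\begin{equation}\label{scaling}
u(t,x)\to\lambda u(\lambda^2t,\lambda x)
\end{equation}
singles out $s=-\frac12$ as the critical Sobolev index. It is classical that
\eqref{nls} is globally well-posed in $L^2$, see \cite{Ts}, and that Schwartz
data give solutions in $C^\infty(\R;\mathcal S)$. We call the latter Schwartz
solutions.

Local in time a-priori bounds below $L^2$ were first obtained by
Christ-Colliander-Tao \cite{CCT} and Koch-Tataru \cite{KT07}, and were extended
to $H^s$, $s\ge-\frac14$, by Koch-Tataru \cite{KT12}. Using complete
integrability, Koch-Tataru \cite{KT18} and Killip-Vi\c san-Zhang \cite{KVZ}
then proved global bounds for all $s>-\frac12$, and
Harrop-Griffiths-Killip-Vi\c san \cite{HKV} proved global well-posedness in
the same range. Recently Ifrim-Martinez-Tataru \cite{IMT} obtained global
dispersive bounds for $s>-\frac12$, for a class of defocusing problems which
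need not be integrable. In $H^{-\frac12}$ there is norm inflation, see
Kishimoto \cite{Ki} and Oh \cite{Oh}.

The transition therefore takes place on a scale finer than the Sobolev one.
For $\Lambda>0$ set
\[
\|u\|_{H^s_\Lambda}^2=\int(\Lambda^2+\xi^2)^s|\hat u|^2d\xi,\qquad
\|u\|_{H^{-\frac12,\sigma}_\Lambda}^2=
\int\frac{\log^{2\sigma}(2+|\xi|/\Lambda)}{(\Lambda^2+\xi^2)^{\frac12}}
|\hat u|^2d\xi .
\]
The Fourier transform is unitary, and $\Lambda$ is omitted when it equals $1$.
In this scale, the logarithmic a-priori bound of \cite[Theorem 4.7]{KVZ}
corresponds to $\sigma=\frac32$, and the norm inflation result of
\cite[Proposition B.3]{Ki} to $\sigma<\frac14$. To our knowledge the range in
between has remained open, and well-posedness has not been known for any
$\sigma$. We show that the threshold for both questions is $\sigma=\frac12$,
and that the endpoint space
\[
X_\Lambda=H^{-\frac12,\frac12}_\Lambda
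\]
lies on the good side.

We say that $Z$ is \emph{admissible} if $Z=H^{-\frac12,\sigma}$ with
$\sigma\ge\frac12$, or $Z=H^s$ with $-\frac12<s<0$. Thus
$L^2\subset Z\subset X$. Implicit constants may depend on $Z$. The first
result is the following.

\begin{theorem}\label{main}
For each admissible $Z$ there is $\varepsilon>0$ with the following property.
If $\Lambda>0$ and $u_0\in L^2$ satisfies $\|u_0\|_{X_\Lambda}<\varepsilon$,
then the solution to \eqref{nls} obeys
\begin{equation}\label{mainbd}
\sup_{t\in\R}\|u(t)\|_{Z_\Lambda}\lesssim\|u_0\|_{Z_\Lambda},
\end{equation}
uniformly in $\Lambda$. In particular this holds for $Z=X$.
\end{theorem}

Large data are handled by increasing $\Lambda$. A comparison of the weights
shows that for $\Lambda\ge1$ and $\sigma\geq\frac12$ we have
\[
\|u\|_{Z_\Lambda}\le\|u\|_Z\lesssim\Lambda\|u\|_{Z_\Lambda},\qquad
\|u\|_{X_\Lambda}\lesssim
\log^{\frac12-\sigma}(2+\Lambda)\|u\|_{H^{-\frac12,\sigma}}.
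\]
Moreover, by dominated convergence and $\|u\|_{X_\Lambda}\le\|u\|_X$,
\begin{equation}\label{tozero}
\lim_{\Lambda\to\infty}\|u\|_{X_\Lambda}=0\quad
\text{uniformly on compact subsets of }X.
\end{equation}
This gives

\begin{cor}
Let $u$ solve \eqref{nls} with $u_0\in L^2$.

a) If $\sigma>\frac12$ and $R=\|u_0\|_{H^{-\frac12,\sigma}}$, then
$\sup_t\|u(t)\|_{H^{-\frac12,\sigma}}\lesssim R\exp(CR^{\frac2{2\sigma-1}})$.

b) If $u_0$ lies in a compact set $\mathcal K\subset X$, then
$\sup_t\|u(t)\|_X\le C(\mathcal K)\|u_0\|_X$.
\end{cor}

We do not know whether the constant in b) can be taken to depend only on
$\|u_0\|_X$. The second result asserts well-posedness in the same sense as in
\cite{HKV}, with no restriction on the size of the data.

\begin{theorem}\label{gwp}
The equation \eqref{nls} is globally well-posed in every admissible space $Z$,
and in particular in $X$. Precisely, for each $T>0$ the map $u_0\mapsto u$
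extends uniquely from the Schwartz space to a continuous map
$Z\to C([-T,T];Z)$.
\end{theorem}

By continuity the extended flow is a group, and the bounds above hold for it.
For $Z=H^s$ Theorem~\ref{gwp} is the result of \cite{HKV}. We do not rely on
that result, and our proof uses neither commuting flows nor local smoothing.

Finally, the space $X$ cannot be enlarged by weakening the weight.

\begin{theorem}\label{inflation}
Let $\omega:[0,\infty)\to[1,\infty)$ be nondecreasing, with
\[
\omega(r)\lesssim1+r,\qquad \liminf_{r\to\infty}\frac{\omega(r)}{\log r}=0,
\]
and set
$\|u\|_\omega^2=\int\omega(|\xi|)\langle\xi\rangle^{-1}|\hat u|^2d\xi$.
Then for either sign and every $\varepsilon>0$ there are a Schwartz solution
$u$ and a time $0<t<\varepsilon$ such that
\[
\|u(0)\|_\omega<\varepsilon,\qquad\|u(t)\|_\omega>\varepsilon^{-1}.
\]
In particular there is norm inflation in $H^{-\frac12,\sigma}$ for
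$0\le\sigma<\frac12$.
\end{theorem}

\subsection{Heuristic considerations}
The following picture explains the exponent $\frac12$; it is made rigorous in
Section~\ref{s:inflation}. Let $K$ be large. Consider a wave which equals
$\mu/x$ on about $K$ dyadic scales, all with $\log(1/|x|)\approx K$. Its two
halves have integrals of size $\mu K$, which cancel. Now place at the origin a
much faster wave, of size $\eta$ in $\dot H^{-\frac12}$, moving to one side.
It crosses one half of the slow wave before the latter has time to disperse,
and rotates the phase of that half by about $\eta^2$. The cancellation is
lost, and the Fourier transform acquires size $\mu\eta^2K$ on the $K$ or so
dyadic frequency scales below those of the slow wave.

If both waves have size $\alpha$ in $H^{-\frac12,\sigma}$ then
$\mu\approx\alpha K^{-\frac12-\sigma}$ and $\eta\approx\alpha K^{-\sigma}$,
and the output has size $\alpha^3K^{1-2\sigma}$. This is a
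$high\times high\times medium\to low$ interaction, the type which is
identified in \cite{IMT} as the main obstruction near $s=-\frac12$. The sharp
exponent comes from spreading the medium frequency wave over many scales.

\subsection{An overview of the proof}
We use the Lax pair of Zakharov and Shabat \cite{ZS}, in the form
\begin{equation}\label{lax}
\psi_x=U\psi,\qquad\psi_t=V\psi,
\end{equation}
where, for $k\in\C$,
\[
U=\begin{pmatrix}\frac k2&u\\ \nu\bar u&-\frac k2\end{pmatrix},\qquad
V=i\begin{pmatrix}\frac{k^2}2-\nu|u|^2&ku+u_x\\
\nu(k\bar u-\bar u_x)&-\frac{k^2}2+\nu|u|^2\end{pmatrix}.
\]
The compatibility condition $U_t-V_x+[U,V]=0$ is equivalent to \eqref{nls}.
Let $\HH=\{\Re k>0\}$. For a Schwartz function $u$ and $k\in\overline\HH$, let
$e^{kx/2}m$ and $e^{-kx/2}n$ be the Jost solutions of $\psi_x=U\psi$,
normalized by $m(-\infty)=(1,0)^T$ and $n(+\infty)=(0,1)^T$. We work with

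\begin{itemize}
\item[(i)] the matrix $M(x;k)$ with columns $m$ and $n$;
\item[(ii)] the sequence $\W(u)=(\W_j(u))_{j\ge0}$, where
$\W_j(u)=2^{j/2}m_2(\cdot\,;2^j)$. This is a nonlinear substitute for the
Littlewood-Paley decomposition. It is measured in the norm
\[
\|\W\|_{\ell_Z}^2=\sum_{j\ge0}\beta_j\|\W_j\|_{L^2}^2,\qquad
\beta_j=\begin{cases}(1+j)^{2\sigma},&Z=H^{-\frac12,\sigma},\\
2^{(1+2s)j},&Z=H^s.\end{cases}
\]
\end{itemize}

The first step is a reformulation of the classical conservation of the
transmission coefficient.

\begin{proposition}\label{p:cons}
For a Schwartz solution $u$, each norm $\|\W_j(u(t))\|_{L^2}$ is independent
of $t$.
\end{proposition}

Let $B_\delta$ be the set of Schwartz functions with $\|u\|_X\le\delta$.
Throughout, $\delta$ is a sufficiently small constant depending only on $Z$.
The second step shows that $\W$ is a good change of variables on $B_\delta$.

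\begin{proposition}\label{p:coer}
Let $u,\tilde u\in B_\delta$, and set
$D=(\|u\|_Z+\|\tilde u\|_Z)\|u-\tilde u\|_X$. Then
\begin{align}
\|\W(u)\|_{\ell_Z}&\approx\|u\|_Z,\label{coer1}\\
\|\W(u)-\W(\tilde u)\|_{\ell_X}&\approx\|u-\tilde u\|_X,\label{coer2}\\
\|\W(u)-\W(\tilde u)\|_{\ell_Z}+D&\approx\|u-\tilde u\|_Z+D.\label{coer3}
\end{align}
\end{proposition}

These two statements imply Theorem~\ref{main}. For Theorem~\ref{gwp} we also
have to compare two different solutions.

\begin{proposition}\label{p:stab}
Let $u_l$, $\tilde u_l$ be sequences of Schwartz solutions which stay in
$B_\delta$ for all times, with $\|u_l(0)-\tilde u_l(0)\|_X\to0$. Then for all
$T>0$ and $\kappa\ge1$ the associated matrices satisfy
\[
\lim_{l\to\infty}\ \sup_{|t|\le T}\ \sup_{|I|=1}
\|M_l(t,\cdot\,;\kappa)-\tilde M_l(t,\cdot\,;\kappa)\|_{L^2(I)}=0,
\]
where $I$ ranges over all unit intervals.
\end{proposition}

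To prove this we show that the transfer matrices of \eqref{lax} form normal
families of entire functions of $k$, even though there is no control over the
coefficients of $V$. The quotient of two limits is then bounded, hence
constant.

Several ingredients have antecedents. Energies obtained by superposing
transmission coefficients are the basis of \cite{KT18,KVZ}. The positivity
identity \eqref{flux} behind Proposition~\ref{p:cons} is classical, and a
version of it for $m_2/m_1$ is used by Klaus \cite{Kl} for nondecaying data.
Liouville's theorem is the usual route to uniqueness in inverse scattering,
see \cite{BC}. For regular bounded solutions, the quotient of two transfer
matrices in time is used to prove uniqueness by Zhang \cite{Zh}; see also
Kotani-Wang-Xu-Zhang \cite{KWXZ}. In \cite{Zh} the growth of the quotient is
read off from the time equation. That is not possible here, and we derive it
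instead from the conservation laws and subharmonicity.

The paper is organized as follows. Section~\ref{s:spaces} contains the
estimates for the function spaces. The Jost solutions are studied in
Section~\ref{s:jost}, where Proposition~\ref{p:cons} is proved.
Section~\ref{s:energy} gives Proposition~\ref{p:coer} and Theorem~\ref{main},
and Section~\ref{s:stab} gives Proposition~\ref{p:stab}.
Theorem~\ref{inflation} is proved in Section~\ref{s:inflation}, and
Theorem~\ref{gwp} in the last section.

\section{The function spaces}\label{s:spaces}

We abbreviate $|u|_\kappa=\|u\|_{H^{-1/2}_\kappa}$. All our norms are invariant
under translation, reflection and complex conjugation, and for $\kappa\ge1$ we
have $|u|_\kappa\lesssim\|u\|_{X_\kappa}\le\|u\|_X$.

\begin{lemma}
For admissible $Z$ we have
\begin{gather}
\sum_{j\ge0}\beta_j2^j\|u\|_{H^{-1}_{2^j}}^2\approx\|u\|_Z^2,\label{w1}\\
\sum_{j\ge0}\frac{\beta_j}{1+j}|u|_{2^j}^2\lesssim\|u\|_Z^2,\label{w2}\\
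|u|_{2^j}\lesssim(1+j)^{-\frac12}\|u\|_X.\label{w3}
\end{gather}
\end{lemma}

\begin{proof}
Where $\langle\xi\rangle\approx2^l$, the weight defining $\|u\|_Z^2$ is
comparable to $\beta_l2^{-l}$. So the first two bounds reduce to
\[
\sum_j\beta_j2^{j-2\max(j,l)}\approx\beta_l2^{-l},\qquad
\sum_j\frac{\beta_j}{1+j}2^{-\max(j,l)}\lesssim\beta_l2^{-l},
\]
which hold for both choices of $\beta_j$. For $Z=X$ the bound \eqref{w2} reads
$\sum_j|u|_{2^j}^2\lesssim\|u\|_X^2$. The terms of this sum are nonincreasing,
and \eqref{w3} follows.
\end{proof}

The function $m_1-1$ does not decay as $x\to+\infty$. We measure it in the
space $Y_\kappa=H^{\frac12}+W^{1,\infty}$, with the norm
\[
\|f\|_{Y_\kappa}=\inf_{f=f_0+f_1}\Big(\|f_0\|_{H^{\frac12}_\kappa}
+\|f_1\|_{L^\infty}+\kappa^{-1}\|f_1'\|_{L^\infty}\Big).
\]
We write $\partial^{-1}$ for integration from $-\infty$.

\begin{lemma}
For Schwartz functions $u,g$ and $f\in Y_\kappa$ we have, uniformly in
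$\kappa>0$,
\begin{align}
|uf|_\kappa&\lesssim\|u\|_{X_\kappa}\|f\|_{Y_\kappa},\label{p1}\\
\kappa^{\frac12}\|uf\|_{H^{-1}_\kappa}&\lesssim|u|_\kappa\|f\|_{Y_\kappa},
\label{p2}\\
\|\partial^{-1}(ug)\|_{Y_\kappa}&\lesssim
\|u\|_{X_\kappa}\|g\|_{H^{\frac12}_\kappa}.\label{p3}
\end{align}
\end{lemma}

\begin{proof}
By scaling we may take $\kappa=1$. Multiplication by a function in
$W^{1,\infty}$ or in $H^1$ is bounded on $L^2$ and on $H^1$, hence on
$H^{\frac12}$ and $H^{-\frac12}$. This settles \eqref{p1} for $f=f_1$. It also
gives $\|f\phi\|_{H^{1/2}}\lesssim\|f\|_{Y_1}\|\phi\|_{H^1}$, and \eqref{p2}
follows by duality.

For $f=f_0$ in \eqref{p1} we use the Hilbert-Schmidt computation of
\cite{KVZ}. The square of the Hilbert-Schmidt norm of
$u:H^{\frac12}\to H^{-\frac12}$ equals
\[
\frac1{2\pi}\iint\frac{|\hat u(\xi)|^2}
{\langle\eta\rangle\langle\xi+\eta\rangle}\,d\eta\,d\xi
\lesssim\int\frac{\log(2+|\xi|)}{\langle\xi\rangle}|\hat u(\xi)|^2d\xi .
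\]

For \eqref{p3} fix a smooth function $\Theta$ which equals $0$ for $x\le-1$
and $1$ for $x\ge1$. Write $\partial^{-1}(ug)=f_0+f_1$, where
\[
f_0=(1_{(0,\infty)}-\Theta)*(ug),\qquad f_1=\Theta*(ug).
\]
The first kernel has compact support and bounded variation, so its Fourier
transform is $O(\langle\xi\rangle^{-1})$. Hence
$\|f_0\|_{H^{1/2}}\lesssim\|ug\|_{H^{-1/2}}$, and \eqref{p1} applies. Next,
\[
|f_1(x)|\le\|u\|_{H^{-\frac12}}\|\Theta(x-\cdot)g\|_{H^{\frac12}}
\lesssim\|u\|_{H^{-\frac12}}\|g\|_{H^{\frac12}},
\]
and the same argument with $\Theta'$ in place of $\Theta$ bounds $f_1'$.
\end{proof}

The absence of a logarithm in \eqref{p2} is what allows us to reach the
endpoint.

\section{The Jost solutions}\label{s:jost}

Let $u$ be a Schwartz function and $k\in\overline\HH$. The function $m$ solves
\begin{equation}\label{meq}
m_1'=um_2,\qquad m_2'+km_2=\nu\bar um_1,
\end{equation}
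and is obtained by iteration from the Volterra system
\[
m_1=1+\partial^{-1}(um_2),\qquad
m_2(x)=\nu\int_{-\infty}^xe^{-k(x-y)}\bar u(y)m_1(y)\,dy.
\]
It is bounded together with its $x$ derivatives, and holomorphic in $k\in\HH$.
For $k\in\HH$ the component $m_2$ is a Schwartz function. If $m^\sharp$ is
associated to the potential $u^\sharp(x)=-\nu\bar u(-x)$, then
\begin{equation}\label{refl}
n_1(x)=m_2^\sharp(-x),\qquad n_2(x)=m_1^\sharp(-x).
\end{equation}
Thus all bounds for $m$ carry over to $n$. As $U$ is trace free, $\det M$ does
not depend on $x$, and for $k\in\HH$ we have
\[
a(k):=\det M(x;k)=m_1(+\infty;k)=n_2(-\infty;k).
\]
In particular $u$ and $u^\sharp$ have the same $a$. Differentiating and using
\eqref{meq} one checks that
\begin{equation}\label{flux}
|m_1(x)|^2-\nu|m_2(x)|^2=1+2\nu\Re k\int_{-\infty}^x|m_2|^2dy .
\end{equation}
Letting $x\to\infty$ we obtain
\begin{equation}\label{aid}
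|a(k)|^2=1+2\nu\Re k\,\|m_2(\cdot\,;k)\|_{L^2}^2,\qquad k\in\HH.
\end{equation}
Hence, for either sign, the function $d=a^{-\nu}$ is holomorphic in $\HH$ and
satisfies $|d|\le1$.

Next let $u$ be a Schwartz solution. Set
$E(\theta)=\diag(e^\theta,e^{-\theta})$ and $\theta=\frac12(kx+ik^2t)$. Then
\begin{equation}\label{Psi}
\Psi(t,x;k)=M(t,x;k)E(\theta)\quad
\text{solves both equations in \eqref{lax}.}
\end{equation}
Indeed, by the compatibility condition the vector
$e^{-\theta}(\partial_t-V)(e^\theta m)=m_t+(\frac{ik^2}2-V)m$ solves
\eqref{meq}. It tends to zero as $x\to-\infty$, so it solves the homogeneous
Volterra system and vanishes. The second column is treated in the same way.

\begin{proof}[Proof of Proposition~\ref{p:cons}]
Since $V$ is trace free, $a=\det\Psi$ is independent of $t$. Now apply
\eqref{aid} with $k=2^j$.
\end{proof}

We need two sets of fixed time bounds. The first holds in all of $\HH$.
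Matrices are measured in the Euclidean norm.

\begin{lemma}
For Schwartz $u$, $k\in\HH$ and any unit interval $I$,
\begin{equation}\label{Mbd}
\|M(\cdot\,;k)\|_{L^2(I)}^2\le2\Big(1+\frac1{\Re k}\Big)\max\{1,|a(k)|^2\}.
\end{equation}
\end{lemma}

\begin{proof}
If $\nu=-1$ then \eqref{flux} gives $|m|\le1$. If $\nu=1$ then \eqref{flux}
and \eqref{aid} give $|m|^2\le|a|^2+2|m_2|^2$ and
$2\|m_2\|_{L^2}^2\le|a|^2/\Re k$. For $n$ use \eqref{refl}.
\end{proof}

The second is perturbative, and concerns real $k$.

\begin{lemma}\label{l:real}
Let $u,\tilde u\in B_\delta$, $z=u-\tilde u$ and $k=\kappa\ge1$. Set
$f=m_1-1$ and $g=m_2$, and define $\tilde f,\tilde g$ likewise. Then
\begin{gather}
\|g\|_{H^{\frac12}_\kappa}\le2|u|_\kappa,\qquad
\|f\|_{Y_\kappa}\lesssim\delta|u|_\kappa,\qquad
|a(\kappa)-1|\le2|u|_\kappa^2\le\tfrac12,\label{fg}\\
\|g-\tilde g\|_{H^{\frac12}_\kappa}\lesssim\|z\|_X,\qquad
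\|f-\tilde f\|_{Y_\kappa}\lesssim\delta|z|_\kappa+|u|_\kappa\|z\|_X.
\label{dfg}
\end{gather}
\end{lemma}

\begin{proof}
All these norms are finite, and
\[
f=\partial^{-1}(ug),\qquad(\kappa+\partial)g=\nu\bar u(1+f).
\]
The operator $\kappa+\partial$ is an isometry from $H^{\frac12}_\kappa$ to
$H^{-\frac12}_\kappa$. So \eqref{p3} and \eqref{p1} give
\[
\|f\|_{Y_\kappa}\le C\delta\|g\|_{H^{\frac12}_\kappa},\qquad
\|g\|_{H^{\frac12}_\kappa}\le|u|_\kappa+C\delta\|f\|_{Y_\kappa}.
\]
Together with $a-1=\int ug\,dx$ this proves \eqref{fg}. The differences solve
\[
f-\tilde f=\partial^{-1}\big(zg+\tilde u(g-\tilde g)\big),\qquad
(\kappa+\partial)(g-\tilde g)=\nu\bar z(1+f)+\nu\bar{\tilde u}(f-\tilde f),
\]
and therefore
\[
\begin{split}
\|f-\tilde f\|_{Y_\kappa}&\lesssim|u|_\kappa\|z\|_X
+\delta\|g-\tilde g\|_{H^{\frac12}_\kappa},\\
\|g-\tilde g\|_{H^{\frac12}_\kappa}&\lesssim|z|_\kappa
+\delta|u|_\kappa\|z\|_X+\delta\|f-\tilde f\|_{Y_\kappa}.
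\end{split}
\]
For small $\delta$ this yields \eqref{dfg}.
\end{proof}

For $\kappa\ge1$ and $|I|=1$ the restriction map $Y_\kappa\to L^2(I)$ is
compact, with norm at most $1$. In view of \eqref{refl} and \eqref{w3} we
obtain

\begin{cor}\label{c:real}
Let $I$ be a unit interval, $\kappa\ge1$ and $u,\tilde u\in B_\delta$.

a) $|d(\kappa)|\ge\frac12$, and $M(\cdot\,;\kappa)$ lies in a compact subset
of $L^2(I)$ which is independent of $u$.

b) $\|M(\cdot\,;\kappa)-\tilde M(\cdot\,;\kappa)\|_{L^2(I)}
\lesssim\|u-\tilde u\|_X$.

c) $\|M(\cdot\,;2^j)-\Id\|_{L^2(I)}+|a(2^j)-1|\lesssim(1+j)^{-\frac12}$ for
$j\ge0$.
\end{cor}

\section{The energy bounds}\label{s:energy}

\begin{proof}[Proof of Proposition~\ref{p:coer}]
With $\kappa=2^j$ and the notation of Lemma~\ref{l:real}, we have
$\W_j(u)=L_ju+r_j(u)$, where
\[
L_ju=\nu\kappa^{\frac12}(\kappa+\partial)^{-1}\bar u,\qquad
r_j(u)=\nu\kappa^{\frac12}(\kappa+\partial)^{-1}(\bar uf).
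\]
The map $L$ is real linear, and $\|Lu\|_{\ell_Z}\approx\|u\|_Z$ by \eqref{w1}.
Set $e_j=|u|_\kappa+|\tilde u|_\kappa$. By \eqref{p2}, \eqref{fg} and
\eqref{dfg},
\[
\|r_j(u)-r_j(\tilde u)\|_{L^2}\lesssim
|z|_\kappa\|f\|_{Y_\kappa}+|\tilde u|_\kappa\|f-\tilde f\|_{Y_\kappa}
\lesssim e_j\big(\delta|z|_\kappa+e_j\|z\|_X\big).
\]
We bound the first factor $e_j$ by $C\delta(1+j)^{-\frac12}$ using \eqref{w3},
and then sum using \eqref{w2}. The outcome is
\[
\|r(u)-r(\tilde u)\|_{\ell_Z}\lesssim\delta^2\|z\|_Z+\delta D.
\]
This proves \eqref{coer3}. If $\tilde u=0$, or if $Z=X$, then
$D\le2\delta\|z\|_Z$. In these cases the entire right hand side is
$O(\delta^2\|z\|_Z)$, and we obtain \eqref{coer1}, respectively \eqref{coer2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By scaling we take $\Lambda=1$, and by the $L^2$ theory we may assume that $u$
is a Schwartz solution. Let $\varepsilon\le\delta$. At any time when
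$u(t)\in B_\delta$, Proposition~\ref{p:cons} and \eqref{coer1} give
\begin{equation}\label{boot}
\|u(t)\|_Z\approx\|\W(u(t))\|_{\ell_Z}=\|\W(u_0)\|_{\ell_Z}\approx\|u_0\|_Z.
\end{equation}
The same relation with $X$ in place of $Z$ shows that $\|u(t)\|_X\le\delta$
implies $\|u(t)\|_X\le C\varepsilon$. If $C\varepsilon<\delta$, then by
continuity $u$ never leaves $B_\delta$, and \eqref{boot} holds for all $t$.
\end{proof}

\section{Local stability}\label{s:stab}

The bound \eqref{Mbd} degenerates on the imaginary axis, and inverting $M$
costs a factor $a^{-1}$. The next lemma shows that neither loss matters for
entire functions. It is an elementary instance of a classical principle for
subharmonic functions, see \cite{Do}.

\begin{lemma}\label{l:sub}
Let $R\ge1$, and let $d$ be holomorphic in $\HH$, with $|d|\le1$ and
$|d(R)|\ge\frac12$. Let $F$ be an entire function with values in a Banach
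space, such that
\[
\max\{\|F(k)\|,\|F(-\bar k)\|\}\le\frac B{|d(k)|}\Big(1+\frac1{\Re k}\Big)
\]
whenever $k\in\HH$, $|k|\le2R$ and $d(k)\neq0$. Then $\|F(k)\|\le CB$ for
$|k|\le R$, with an absolute constant $C$.
\end{lemma}

\begin{proof}
Applying linear functionals, we may assume that $F$ is scalar and that $B=1$.
Let $S=\{k\in\HH:|k|\le2R\}$. For $|k_0|\le R$, the sub-mean value inequality
on the disc of radius $R$ centered at $k_0$ gives
\[
\log|F(k_0)|\le\frac2{\pi R^2}\int_S
\Big[\log\Big(1+\frac1{\Re k}\Big)+\log\frac1{|d(k)|}\Big]dA(k).
\]
The integral of the first term is at most
$4R\int_0^{2R}\log(1+1/s)\,ds\lesssim R^2$. For the second term we map $\HH$
onto the unit disc by $\zeta=(k-R)/(k+R)$. The sub-mean value inequality for
$\log|d|$ at $\zeta=0$ becomes
\[
\int_\HH\frac{4R^2}{|k+R|^4}\log\frac1{|d(k)|}\,dA(k)
\le\pi\log\frac1{|d(R)|}\le\pi\log2.
\]
The integrand is nonnegative and $|k+R|\le3R$ in $S$. Hence the integral of
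the second term is $O(R^2)$ as well.
\end{proof}

We also use Vitali's theorem for Banach space valued functions
\cite[\S3.14]{HP}: a locally bounded sequence of holomorphic functions on a
domain, which converges in norm on a set with an accumulation point in the
domain, converges locally uniformly in norm.

\begin{proof}[Proof of Proposition~\ref{p:stab}]
Suppose that the conclusion fails for some $T$ and some $\kappa_0\ge1$. We
translate each pair $u_l,\tilde u_l$ in space, which does not affect the
hypotheses, and pass to a subsequence. Then there are times $t_l\to t_*$ such
that, with $I=(0,1)$,
\begin{equation}\label{contra}
\inf_l\|M_l(t_l,\cdot\,;\kappa_0)-\tilde M_l(t_l,\cdot\,;\kappa_0)\|_{L^2(I)}>0.
\end{equation}

{\bf Step 1: Limits of the Jost solutions.}
The functions $a_l,\tilde a_l$ are locally bounded in $\HH$, uniformly in $l$.
For $\nu=-1$ this is because $|a_l|\le1$. For $\nu=1$ it follows from
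Harnack's inequality, since $\log|a_l|$ is a nonnegative harmonic function and
$|a_l(1)|\le2$. By \eqref{Mbd}, the four sequences
\[
M_l(0),\qquad\tilde M_l(0),\qquad M_l(t_l),\qquad\tilde M_l(t_l)
\]
of holomorphic maps $\HH\to L^2(I)$ are then locally bounded. By
Corollary~\ref{c:real}(a) they converge, along a subsequence, at every
rational $\kappa\ge1$. By Vitali's theorem they converge locally uniformly in
$\HH$. We denote the limits by $M^0$, $\tilde M^0$, $M^1$ and $\tilde M^1$.

Corollary~\ref{c:real}(b) shows that $M^0=\tilde M^0$ on $[1,\infty)$, and so
in all of $\HH$. Determinants pass to the limit in $L^1(I)$, and
$a_l,\tilde a_l$ do not depend on time. Thus $a_l$ and $\tilde a_l$ have a
common limit $a$, and for each $k\in\HH$
\[
\det M^0=\det M^1=\det\tilde M^1=a(k)\qquad\text{a.e. in }I.
\]
The limits inherit \eqref{Mbd} and Corollary~\ref{c:real}(c). The function
$d=a^{-\nu}$ satisfies $|d|\le1$ in $\HH$ and $|d|\ge\frac12$ on $[1,\infty)$.

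{\bf Step 2: Limits of the transfer matrices.}
For $x,y\in I$ and $k\in\C$, let $\Phi_l(x,y;k)$ be the value at $(t_l,x)$ of
the matrix solution to \eqref{lax}, with $u=u_l$, which equals $\Id$ at
$(0,y)$. This solution exists by the compatibility condition. As $U$ and $V$
are polynomials in $k$, $\Phi_l$ is an entire function of $k$ with values in
$L^2(I^2)$. Both $U$ and $V$, and therefore also $\Phi_l$, have the symmetry
\begin{equation}\label{sym}
F(-\bar k)=J\overline{F(k)}J^{-1},\qquad
J=\begin{pmatrix}0&1\\ \nu&0\end{pmatrix}.
\end{equation}
Since $J$ is unitary, this implies $\|F(-\bar k)\|=\|F(k)\|$.

For $k\in\HH$, \eqref{Psi} gives $\Psi_l(t_l,x)=\Phi_l\Psi_l(0,y)$. Writing
$\adj$ for the adjugate, which is a linear isometry on $2\times2$ matrices, we
deduce that
\begin{equation}\label{Phi}
a_l\Phi_l=M_l(t_l,x)\,E\big(\tfrac12(k(x-y)+ik^2t_l)\big)\,\adj M_l(0,y).
\end{equation}
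For either sign, $\max\{1,|a_l|^2\}/|a_l|=1/|d_l|$. So by \eqref{Mbd}, for
every $R\ge1$,
\[
\|\Phi_l(k)\|_{L^2(I^2)}\le\frac{C(R,T)}{|d_l(k)|}\Big(1+\frac1{\Re k}\Big),
\qquad k\in\HH,\quad|k|\le2R.
\]
By \eqref{sym} and Lemma~\ref{l:sub}, the sequence $\Phi_l$ is locally bounded
in the whole complex plane. By \eqref{Phi} and Step 1, it converges in
$L^2(I^2)$ at each $k\in\HH$ with $a(k)\ne0$. Vitali's theorem now shows that
it converges to an entire function $\Phi:\C\to L^2(I^2)$. In the same way
$\tilde\Phi_l\to\tilde\Phi$. Both limits satisfy \eqref{sym}. With
$E_*=E(\frac12(k(x-y)+ik^2t_*))$, for $k\in\HH$ we have
\begin{equation}\label{Philim}
a\Phi=M^1(x)E_*\adj M^0(y),\qquad a\tilde\Phi=\tilde M^1(x)E_*\adj M^0(y).
\end{equation}

{\bf Step 3: The quotient.}
The function $G=\Phi\adj\tilde\Phi$ is entire with values in $L^1(I^2)$, and
satisfies \eqref{sym}. When we insert \eqref{Philim}, the factors $M^0$ and
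$E_*$ cancel:
\[
G=a^{-1}M^1(x)\adj\tilde M^1(x),\qquad k\in\HH,\quad a(k)\ne0.
\]
Hence \eqref{Mbd} gives
\[
\|G(k)\|_{L^1(I^2)}\le\frac2{|d(k)|}\Big(1+\frac1{\Re k}\Big).
\]
This time the constant is independent of $|k|$. Applying Lemma~\ref{l:sub} for
all $R\ge1$ we find that $G$ is bounded, so it does not depend on $k$. By
Corollary~\ref{c:real}(c) we have $G(2^j)\to\Id$ in $L^1(I^2)$ as $j\to\infty$.
Thus $G=\Id$. Since $a(\kappa_0)\ne0$, it follows that
$M^1(\kappa_0)=\tilde M^1(\kappa_0)$, which contradicts \eqref{contra}.
\end{proof}

\section{Norm inflation}\label{s:inflation}

Here we prove Theorem~\ref{inflation}. Besides the Strichartz estimates, we
use the decay theorem of Hayashi-Naumkin \cite{HN}: for either sign, if
$A=\|u_0\|_{H^1}+\|xu_0\|_{L^2}$ is sufficiently small, then the solution to
\eqref{nls} satisfies
\begin{equation}\label{HN}
\|u(t)\|_{L^\infty}\lesssim A\langle t\rangle^{-\frac12}.
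\end{equation}

\subsection{The fast wave}
Fix $\phi_0\in C_0^\infty(0,1)$ with $\Im\int\phi_0\bar\phi_0'\,dx\ne0$. For
$0<\eta\le\eta_0\ll1$ set
\[
\rho(x)=\eta\big(\phi_0(x)-\phi_0(x+1)\big),\qquad
h_0=\frac{\nu\bar\rho'+\bar\rho^2\rho'}{1-|\rho|^4}.
\]
The last expression is odd in $\rho$, so $\int h_0\,dx=0$, and
\begin{equation}\label{h0}
|\hat h_0(\xi)|\lesssim\eta\min\{|\xi|,|\xi|^{-13}\}.
\end{equation}
Let $h$ be the solution to \eqref{nls} with data $h_0$, and let
$(p,q)^T=m(t,x;0)$ be its Jost solution at $k=0$. By \eqref{Psi},
\begin{equation}\label{pq}
p_x=hq,\quad q_x=\nu\bar hp,\qquad
p_t=-i\nu|h|^2p+ih_xq,\quad q_t=-i\nu\bar h_xp+i\nu|h|^2q.
\end{equation}
It follows that both $p$ and $\bar q$ solve the linear equation
\begin{equation}\label{linear}
i\varphi_t+\varphi_{xx}=2\nu|h|^2\varphi.
\end{equation}

\begin{lemma}\label{l:pq}
At $t=0$ we have $(p,q)=(1,0)$ for $x\le-1$ and $(p,q)=(e^{i\gamma},0)$ for
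$x\ge1$, where $\gamma$ is real and $|\gamma|\approx\eta^2$. At all times,
\[
\|q(t)\|_{L^2}+\|q(t)\|_{L^\infty}\lesssim\eta,\qquad
\|p(t)-1\|_{L^\infty}\lesssim\eta^2.
\]
\end{lemma}

\begin{proof}
The choice of $h_0$ ensures that $\rho'=\nu\bar h_0-h_0\rho^2$. Hence at $t=0$
we have $p=\exp\partial^{-1}(h_0\rho)$ and $q=\rho p$. By \eqref{flux},
$|p|^2-\nu|q|^2=1$. The first claim follows, since
\[
\int h_0\rho\,dx=2\nu\eta^2\int\phi_0\bar\phi_0'\,dx+O(\eta^4).
\]
By \eqref{pq}, $q_x$ and $q_t$ are Schwartz functions of $x$, locally uniformly
in $t$. So $q(t,\pm\infty)=q(0,\pm\infty)=0$, and $q(t)$ is a Schwartz
function. The potential in \eqref{linear} is real, therefore
$\|q(t)\|_{L^2}=\|q(0)\|_{L^2}\lesssim\eta$. Finally,
$|p-1|\le\|h\|_{L^2}\|q\|_{L^2}\lesssim\eta^2$ and $|q|^2=\nu(|p|^2-1)$.
\end{proof}

The linearization of \eqref{nls} at $h$ is given by
\[
\mathcal Lw=iw_t+w_{xx}-4\nu|h|^2w-2\nu h^2\bar w .
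\]
It is well known that squared eigenfunctions solve the linearized equation,
see \cite{Ka}. In our case \eqref{pq} and \eqref{linear} give
\[
(i\partial_t+\partial_x^2-4\nu|h|^2)p^2=2h^2q^2,\qquad
(i\partial_t+\partial_x^2-4\nu|h|^2)\bar q^2=2h^2\bar p^2.
\]
Consequently, for any smooth function $f=f(x)$,
\begin{equation}\label{Lw}
\mathcal L(fp^2+\nu\bar f\bar q^2)
=f''p^2+\nu\bar f''\bar q^2+4h(f'pq+\bar f'\bar p\bar q).
\end{equation}

\subsection{The slow wave}
Let $N$ be large and $K=\log N$. Fix a real even function
$\chi\in C_0^\infty(-2,2)$ which equals $1$ on $[-1,1]$, and set
\[
F(x)=\frac{\chi(N^{-21}x)-\chi(N^{-20}x)}x.
\]
Then $F$ is odd and supported in $N^{20}\le|x|\le2N^{21}$, with
$|F^{(j)}|\lesssim|x|^{-1-j}$ and $\int_0^\infty F\,dx=K$. Moreover
$\hat F(\xi)=-i\int_{N^{20}\xi}^{N^{21}\xi}\hat\chi$, so that
\begin{equation}\label{Fhat}
|\hat F(\xi)|\lesssim\min\{N^{21}|\xi|,\,1,\,(N^{20}|\xi|)^{-2}\}.
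\end{equation}

\begin{lemma}\label{l:low}
Let $\eta_0$ be sufficiently small and $N$ sufficiently large. Assume that
$K^{-\frac12}\le\eta\le\eta_0$ and $0<\mu\le1$. Let $u$ solve \eqref{nls} with
data $h_0+\mu F$, and let $T=N^{25}$. Then
\[
\Big(\int_{N^{-23}}^{N^{-22}}|\hat u(T,\xi)-\hat h(T,\xi)|^2\frac{d\xi}\xi
\Big)^{\frac12}\ge c\mu\eta^2K^{\frac32}-CN^{-\frac12},
\]
with $c,C>0$ independent of $\eta$, $\mu$ and $N$.
\end{lemma}

\begin{proof}
Let $f=\mu F$ for $x<0$ and $f=\mu e^{-2i\gamma}F$ for $x\geq0$, and set
$w=fp^2+\nu\bar f\bar q^2$. By Lemma~\ref{l:pq} we have $w(0)=\mu F$ and
$|w|\lesssim|f|$. Also
\[
\|f\|_{L^2}\lesssim N^{-10},\qquad\|f\|_{L^\infty}\lesssim N^{-20},\qquad
\|f'\|_{L^\infty}+\|f''\|_{L^2}\lesssim N^{-40}.
\]
The function $h+w$ solves \eqref{nls} up to an error
$\mathcal E=\mathcal Lw+O(|h||w|^2+|w|^3)$. By \eqref{Lw} it satisfies
$\|\mathcal E(t)\|_{L^2}\lesssim N^{-40}$ for all $t$.

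We first estimate $z=u-h-w$, for which
\[
|iz_t+z_{xx}|\lesssim|h+w|^2|z|+|z|^3+|\mathcal E|,\qquad z(0)=0.
\]
By \eqref{HN} we have $\int_0^T\|h+w\|_{L^\infty}^2dt\lesssim1+\eta^2K$.
Divide $[0,T]$ into $O(1+\eta^2K)$ intervals $J_i=[\tau_{i-1},\tau_i]$, on each
of which this integral is below a small absolute constant. We apply the
Strichartz estimate in $S_i=(L^\infty L^2\cap L^4L^\infty)(J_i)$, placing the
source in $L^1L^2$. The linear term is absorbed, and we are left with
\[
\|z\|_{S_i}\lesssim\|z(\tau_{i-1})\|_{L^2}+N^{-15}+T^{\frac12}\|z\|_{S_i}^3.
\]
The same holds on initial subintervals of $J_i$. The cubic term can be
absorbed as long as the norm of $z$ is at most $N^{-13}$. By continuity and
induction, there is a constant $C_1$ such that $\|z\|_{S_i}\le C_1^iN^{-15}$
for as long as $C_1^i\le N$. If $\eta_0$ is small and $N$ is large this covers
all the intervals. Hence
\[
\|z(T)\|_{L^2}\le N^{-14}.
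\]

Next we simplify $w(T)$. For $|x|\le2N^{21}$, \eqref{pq} and \eqref{HN} give
\[
|p(T,x)-p(T,0)|\le|x|^{\frac12}\|h(T)\|_{L^\infty}\|q(T)\|_{L^2}\lesssim N^{-2},
\]
while $\|fq^2\|_{L^2}\lesssim N^{-20}$. With $c_0=p(T,0)^2$ we therefore have
\begin{equation}\label{final}
\|u(T)-h(T)-c_0f\|_{L^2}\lesssim N^{-12},\qquad|c_0|\ge\tfrac12.
\end{equation}
Now $\int f\,dx=\mu K(e^{-2i\gamma}-1)$ and $\|xf\|_{L^1}\lesssim\mu N^{21}$.
Since $\eta^2K\ge1$, it follows that $|\hat f(\xi)|\gtrsim\mu\eta^2K$ for
$|\xi|\le N^{-22}$. This accounts for the main term in the lemma. The error in
\eqref{final} contributes $O(N^{\frac{23}2-12})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{inflation}]
Let $N_i=\exp(25^i)$ and $b_i=\omega(N_i)/\log N_i>0$. On $[N_i,N_{i+1}]$ we
have $\omega(r)/\log r\ge b_i/25$, so $\liminf b_i=0$. Thus there are
infinitely many $i$ with $b_{i+1}\le\min_{j\le i}b_j$, and $b_{i+1}\to0$ along
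them. We take $N=N_i$ for such $i$, and set $\Omega=\omega(N^{25})$. Then
\[
\Omega\le25\,\omega(N),\qquad K/\Omega\to\infty.
\]
Given $0<\alpha\le\eta_0$, choose
\[
\eta=\alpha\Omega^{-\frac12},\qquad\mu=\alpha(K\Omega)^{-\frac12}.
\]
For large $N$ Lemma~\ref{l:low} applies. Let $u^\lambda$ and $h^\lambda$ be
the solutions obtained from $u$ and $h$ by the scaling \eqref{scaling} with
$\lambda=N^{24}$.

For any Schwartz function $v$, splitting at frequency $N^{25}$ gives
\[
\|\lambda v(\lambda\,\cdot)\|_\omega^2\lesssim
\Omega\int|\hat v|^2\frac{d\xi}{|\xi|}+N^{24}\int_{|\xi|>N}|\hat v|^2d\xi .
\]
By \eqref{h0} and \eqref{Fhat} we conclude that
\[
\|u^\lambda(0)\|_\omega^2+\|h^\lambda(0)\|_\omega^2
\lesssim\Omega(\eta^2+\mu^2K)=2\alpha^2.
\]
On the other hand, the scaling takes $T$ to $t=N^{-23}$, and the frequency
interval of Lemma~\ref{l:low} to $[N,N^2]$. Hence, for large $N$,
\[
\|u^\lambda(t)-h^\lambda(t)\|_\omega\gtrsim
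\Omega^{\frac12}\big(c\mu\eta^2K^{\frac32}-CN^{-\frac12}\big)
=c\alpha^3\frac K\Omega-C\Big(\frac\Omega N\Big)^{\frac12},
\]
which tends to infinity. We fix $\alpha$ small and then take $N$ large. At
least one of the two solutions $u^\lambda$, $h^\lambda$ then has the required
properties.
\end{proof}

\section{Conclusion}

It remains to combine Propositions~\ref{p:cons}, \ref{p:coer} and \ref{p:stab}
into a proof of Theorem~\ref{gwp}. The Schwartz space is dense in $Z$, and a
map into a complete metric space which preserves Cauchy sequences has a unique
continuous extension to the closure of its domain. So it suffices to take
Schwartz solutions $u_l$ whose data converge in $Z$, and to show that they form
a Cauchy sequence in $C([-T,T];Z)$ for every $T$.

By \eqref{tozero}, after a single rescaling the norms $\|u_l(0)\|_X$ are all as
small as we wish. By Theorem~\ref{main} we may then assume that
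\[
u_l(t)\in B_\delta\quad\text{for all }l\text{ and }t,\qquad
\sup_{l,t}\|u_l(t)\|_Z<\infty.
\]

{\bf Step 1: A single component of $\W$.}
Fix $\kappa=2^j$, and let $m^l$ be the Jost solution for $u_l$ at $k=\kappa$.
This sequence is bounded in the norm
$\sup_{|t|\le T}\sup_{|I|=1}\|\cdot\|_{L^2(I)}$. It is also Cauchy in this
norm, for otherwise two of its subsequences would contradict
Proposition~\ref{p:stab}. To upgrade this to $L^2(\R)$ we use \eqref{flux}:
\[
Q_l(t,R):=\int_R^{R+1}\!\int_{-\infty}^x|m_2^l|^2\,dy\,dx
=\frac\nu{2\kappa}\int_R^{R+1}\big(|m_1^l|^2-\nu|m_2^l|^2-1\big)dx.
\]
The right hand side shows that $Q_l$ is uniformly Cauchy on $[-T,T]\times\R$.
The same is then true, for $R\geq0$, of
\[
P_l(t,R)=Q_l(t,-R-1)+Q_l(t,+\infty)-Q_l(t,R),
\]
which satisfies
\[
\int_{|y|>R+1}|m_2^l|^2dy\le P_l(t,R)\le\int_{|y|>R}|m_2^l|^2dy.
\]
For fixed $l$ the map $t\mapsto m_2^l(t)$ is continuous into $L^2$ by
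\eqref{dfg}, so $P_l(t,R)\to0$ as $R\to\infty$, uniformly for $|t|\le T$. Since
$P_l$ is uniformly Cauchy, this convergence is uniform in $l$ as well. Combined
with the convergence on bounded intervals, this shows that $\W_j(u_l)$ is
Cauchy in $C([-T,T];L^2)$.

{\bf Step 2: The summation in $j$.}
By \eqref{coer3} the sequence $\W(u_l(0))$ is Cauchy in $\ell_Z$, so its tails
are uniformly small. By Proposition~\ref{p:cons} the norms of the tails do not
depend on time:
\[
\lim_{j_0\to\infty}\ \sup_{l,t}\ \sum_{j>j_0}\beta_j\|\W_j(u_l(t))\|_{L^2}^2=0.
\]
Together with Step 1, this shows that $\W(u_l(t))$ is Cauchy in $\ell_Z$, and
hence in $\ell_X$, uniformly for $|t|\le T$. By \eqref{coer2} the sequence
$u_l$ is Cauchy in $C([-T,T];X)$. Therefore the term $D$ in \eqref{coer3},
formed with $u_l(t)$ and $u_{l'}(t)$, tends to zero uniformly as
$l,l'\to\infty$. Then \eqref{coer3} shows that $u_l$ is Cauchy in
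$C([-T,T];Z)$. This proves Theorem~\ref{gwp}. \qed

\end{document}
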